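# Bottleneck Matching and Reverse Disjoint Paths in the Plane in Almost Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given $n$ red and blue points in the plane, the bottleneck matching problem asks for a red–blue matching of prescribed size whose longest edge is as short as possible. We solve it exactly in $n^{1+o(1)}$ time, with high probability. The best previous bound that we know of is $O(n^{4/3+\varepsilon})$. The new bound also holds for maximum matching in a bipartite unit disk graph, and for finding the smallest radius at which a unit disk graph has $k$ vertex-disjoint paths between two given sets.

The decision procedure rests on a structural fact. For any current matching, the residual graph can be replaced by a network of near-linear size, at the price of polylogarithmic congestion. Polylogarithmically many maximum flow computations on such networks therefore give a maximum matching. The procedure consults the radius in only polylogarithmically many batches of comparisons, so the optimization problem needs no distance selection.

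## 1 Introduction

This paper concerns the *bottleneck matching problem* in the plane. The input consists of a set $A$ of red points and a set $B$ of blue points, $n$ points in all, and an integer $1\le k\le\min(|A|,|B|)$. Points may coincide. For $r\ge0$, let $G_r$ be the bipartite graph that joins $a\in A$ to $b\in B$ when their Euclidean distance $|ab|$ is at most $r$. Equivalently, $G_r$ records the red–blue intersections among the disks of radius $r/2$ around the points.

The decision version asks whether $G_r$ has a matching with $k$ edges. The optimization version asks for the smallest value $r^*$ at which it does. For $k=|A|=|B|$, this value is the bottleneck distance between the two sets.

Kaplan, Katz, Saban and Sharir [14] studied the analogous *reverse shortest path* problem, in which the graph must contain a short path. They solved it faster than the roughly $n^{4/3}$ time of distance selection. For matching, that cost has so far been paid twice: once to search for $r^*$, and once more to represent $G_r$ in the decision procedure.

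**Our contributions:** We remove both costs. Throughout, $O^*(\cdot)$ hides factors $n^{o(1)}$, and $\widetilde O(\cdot)$ hides polylogarithmic factors.

In Section 3 we compute a maximum matching in $G_r$ in $O^*(n)$ time. In Section 4 we compute $r^*$ and an optimal matching within the same bound. Both algorithms are randomized and are correct with high probability. They take $\widetilde O(n)$ time, apart from polylogarithmically many maximum flow computations on networks with $\widetilde O(n)$ arcs.

The same bound follows for the *reverse disjoint paths problem* in unit disk graphs, where we seek the smallest radius that allows $k$ vertex-disjoint paths between two given sets.

**Our techniques:** We sparsify the residual graph of the current matching, and never represent $G_r$ itself. There are three ingredients.

The first is an exchange property. Suppose that a red point $u$ is matched to $u'$ and is also adjacent to a blue point $b$. If another red point $v$ lies in the union of the disks of radius $r$ around $u'$ and $b$, then $v$ reaches $b$ either directly or along the alternating path $v,u',u,b$. Apart from pairs that are trivial to handle, we cover the red–blue pairs by *blocks* of near-linear total size. In each block, one side is linearly ordered so that this exchange is available whenever $v$ is below $u$. Within a block, a single path needs only the highest neighbor of $b$.

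The second ingredient makes this work for many paths at once. Each point $b$ selects polylogarithmically many neighbors, called *hubs*, so that an entire matching can be diverted to hubs without overloading any of them.

The third is parametric search [18]. It applies because the flow computations do not look at $r$, and the geometric steps can be batched.

Several earlier ideas enter the construction:

- The hubs are drawn from a variant of shallow cuttings [11, 17].
- Points that occur in too many conflict lists are postponed, as in Chan's dynamic convex hull structure [7].
- We search trees of Voronoi diagrams as in [14].
- Grids that turn unit circles into pseudo-lines are standard [9, 12].

Our guarantee is similar in spirit to that of reliable spanners [4]. Karger and Levine [15] sparsified residual graphs to compute flows in undirected graphs.

**Previous work:** Efrat, Itai and Katz [12] solved the bottleneck matching problem in $O(n^{3/2}\log n)$ time, by implementing the Hopcroft–Karp algorithm with geometric data structures. Cabello, Cheng, Cheong and Knauer [5] combined biclique covers [13] with almost linear maximum flow [10]. They obtained $O(n^{1+\varepsilon})$ time in the $L_\infty$ metric and $O(n^{4/3+\varepsilon})$ time in the Euclidean plane. We know of no better Euclidean bound, even for the decision version.

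The uncolored problem is of a different nature. There the points of a grid cell form a clique, which permits sparsification and gives $O^*(n^{\omega/2})$ time [2, 16], where $\omega$ is the matrix multiplication exponent. In our setting there are no edges within a color.

Cabello and Mulzer [6] found disjoint paths and minimum vertex cuts in disk graphs in $\widetilde O(n^{3/2})$ time. The reverse shortest path bounds of [14], which build on [1], were improved by Chan and Huang [8].

## 2 Preliminaries

We work in the real RAM with square roots. "With high probability" (w.h.p.) means with probability at least $1-n^{-c}$, for any prescribed constant $c$. The coordinates of a point $p$ are $x_p,y_p$. Two points are *neighbors* if they are adjacent in $G_r$. We write $f(t)=\sqrt{r^2-t^2}$, which is a strictly concave function.

**Maximum flow.** In a directed network with $m$ arcs and polynomially bounded integer capacities, an integral maximum flow can be computed in $m^{1+o(1)}$ time [10], even deterministically [3].

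**Voronoi trees.** Given a sequence of point sets, put them at the leaves of a balanced binary tree. At each node store the Voronoi diagram of all the points below it. This takes near-linear time, and the nearest neighbor of a query among the points of any node can be found in $O(\log n)$ time.

**Augmenting walks.** Let $M$ be a matching. We denote the mate of a matched point $p$ by $p'$, and call unmatched points *free*. For a set $E\supseteq M$ of red–blue edges, direct every edge from red to blue, and add a reversed copy of each edge of $M$. An *augmenting walk* is a directed walk from a free red point to a free blue point.

**Lemma 1.** *If $E$ contains $F$ augmenting walks that together visit each point at most $\alpha$ times, then $E$ contains a matching with at least $|M|+F/\alpha$ edges.*

*Proof.* Sending $1/\alpha$ units along each walk gives a flow that respects unit vertex capacities. By integrality there are at least $F/\alpha$ vertex-disjoint simple paths from free red points to free blue points. A matched red point $a$ can only be entered from $a'$, so a simple path does not use the arc $a\to a'$. Hence these are ordinary augmenting paths. ∎

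**The grid.** After scaling we assume $1\le r\le1.001$, and we use a square grid whose cells have diameter $0.001$. No floor function is needed. Shortening every gap longer than $2$ between consecutive coordinates to length $2$ preserves $G_r$ and its edge lengths, and the cells can then be found by binary search.

A pair of cells is *near* if their centers are at distance at most $0.99$, *far* if that distance exceeds $1.01$, and *critical* otherwise. For a near pair, every red point of one cell is a neighbor of every blue point of the other. For a far pair, none is. Each cell belongs to $O(1)$ pairs that are not far. This classification does not depend on $r$.

**Splitting.** Suppose that every element of two sets $X,Y$ has a real key. Sort $X\cup Y$ and cut it into two halves, and let $t$ be the last key of the first half. Pair the part of $X$ in each half with the part of $Y$ in the other half, and recurse on both halves.

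This partitions $X\times Y$ into products $X_1\times Y_1$. Each product has a *threshold* $t$, such that the keys of one factor are all at most $t$ and the keys of the other are all at least $t$. Each element occurs in $O(\log n)$ products. We call this operation *splitting* by the given keys.

## 3 Maximum matching in bipartite unit disk graphs

The algorithm maintains a matching $M$ in $G_r$ and enlarges it in rounds. We first develop the two structures that each round builds.

### 3.1 Ordered blocks

A *red block* consists of sets $X\subseteq A$ and $Y\subseteq B$, lying in the two cells of a critical pair, and a linear order $\preceq$ on $X$. We require that either all the points of $X$ are free, or all are matched and satisfy the following condition:

$$
v\preceq u,\quad b\in Y,\quad |ub|\le r\qquad\Longrightarrow\qquad |vb|\le r\ \text{ or }\ |vu'|\le r. \tag{$\star$}
$$

The words "higher" and "highest" will refer to this order. A *blue block* is defined in the same way, with the colors exchanged.

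**Lemma 2.** *For any matching $M$ in $G_r$, one can construct in $\widetilde O(n)$ time a collection of blocks with the following properties. Every red–blue pair whose cells form a critical pair belongs to a block, and every point belongs to at most $\beta=O(\log^3n)$ blocks.*

*Proof.* Fix a critical pair $(\sigma,\tau)$. Classify the red points of $\sigma$ by the cell of their mate, with a separate class for the free points. Classify the blue points of $\tau$ in the same way. There are $O(1)$ classes, so it suffices to treat one red class $X$ and one blue class $Y$. When the mates exist, let $\tau'$ be the cell of the mates of $X$, and let $\sigma'$ be the cell of the mates of $Y$.

*Case 1: an easy side.* If $X$ is free, or if $(\sigma,\tau')$ is near, then $(X,Y)$ is a red block under any order. Symmetrically, if $Y$ is free or $(\sigma',\tau)$ is near, we have a blue block.

Otherwise both $(\sigma,\tau')$ and $(\sigma',\tau)$ are critical. Using cell centers, consider two angles: the angle at $\sigma$ between $\tau$ and $\tau'$, and the angle at $\tau$ between $\sigma$ and $\sigma'$.

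*Case 2: one of the angles is at most $120^\circ$.* By symmetry, suppose that it is the angle at $\sigma$. Choose coordinates in which its bisector points downward. Every $a\in\sigma$ and $p\in\tau\cup\tau'$ then satisfy $y_a>y_p$ and $|x_a-x_p|<0.9$. Hence

$$
|ap|\le r\iff y_a\le y_p+f(x_a-x_p).
$$

Split $X\times Y$ by the keys $x_{v'}$ for $v\in X$ and $x_b$ for $b\in Y$. In a product with threshold $t$, order the red points by increasing value of

$$
\eta(v)=y_v-f(x_v-t).
$$

To verify $(\star)$, let $\eta(v)\le\eta(u)$ and $|ub|\le r$. The threshold separates $x_b$ from $x_{u'}$, so some $p\in\{b,u'\}$ satisfies $(x_p-t)(x_v-x_u)\ge0$. By the concavity of $f$,

$$
y_v-y_u\ \le\ f(x_v-t)-f(x_u-t)\ \le\ f(x_v-x_p)-f(x_u-x_p).
$$

Since $|up|\le r$, we have $y_u\le y_p+f(x_u-x_p)$. Adding this inequality gives $|vp|\le r$.

*Case 3: both angles exceed $120^\circ$.* Choose coordinates in which the center of $\tau$ is vertically above that of $\sigma$. The cells $\tau',\sigma,\tau,\sigma'$ then have disjoint $y$-ranges, in this increasing order. For each $p\in X\cup Y$ put $\phi(p)=2x_p-x_{p'}$.

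We first observe that, for $u,v\in X$ and $b\in Y$ with $|ub|\le r$, the conclusion of $(\star)$ holds whenever

$$
x_v\ \text{ lies between }\ x_u\ \text{ and }\ x_u+\bigl(x_b-\phi(u)\bigr). \tag{1}
$$

Indeed, the disks of radius $r$ around $b$ and $u'$ both contain $u$, and hence both contain $b+u'-u$. The abscissae of these two points are the endpoints in (1). By convexity, both disks contain a point $q$ with $x_q=x_v$. Recall that $y_{u'}<y_v<y_b$. If $y_v\ge y_q$ then $|vb|\le|qb|\le r$, and otherwise $|vu'|\le|qu'|\le r$. The same observation holds with the colors exchanged.

Now split three times, each time within every product of the preceding step:

1. By the keys $\phi(v)$ and $x_b$, with threshold $t_1$.
2. By the keys $x_v$ and $\phi(b)$, with threshold $t_2$.
3. By the keys $|x_v-t_2|$ and $|x_b-t_1|$, with threshold $t_3$.

Consider a final product $X_1\times Y_1$. Suppose first that $|x_v-t_2|\le t_3\le|x_b-t_1|$ throughout it. All the red abscissae lie on one side of $t_2$, so they lie in an interval of length $t_3$. Since $t_1$ separates $\phi(u)$ from $x_b$, one of the following holds:

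- $x_b-\phi(u)\ge t_3$ for all $u\in X_1$ and $b\in Y_1$. We order $X_1$ by decreasing abscissa.
- $x_b-\phi(u)\le-t_3$ for all $u\in X_1$ and $b\in Y_1$. We order $X_1$ by increasing abscissa.

In both situations $v\preceq u$ implies (1), so we have a red block. If instead $|x_b-t_1|\le t_3\le|x_v-t_2|$ throughout the product, the same argument with the colors exchanged gives a blue block.

Each point belongs to $O(\log^3n)$ products, and the construction only requires sorting. ∎

### 3.2 Hubs

We describe the selection of hubs for red blocks; blue blocks are symmetric. The first step groups the blue points so that the highest neighbors of each group form a short list.

**Lemma 3.** *There is a value $\lambda=O(\log^3n)$ for which the following holds. Let $X\subseteq A$ and $Y\subseteq B$ lie in the two cells of a critical pair. Suppose that $X$ is linearly ordered, $|X|\le m\le n$, and $h$ is an integer with $1\le h\le2m$. In $\widetilde O(m+|Y|)$ time we can construct subsets of $X$, called lists, and assign $O(\log n)$ of them to each $b\in Y$, so that w.h.p.:*

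*(a) Each list has at most $\lambda h$ elements, and the total size of the lists is at most $\lambda m$.*

*(b) For each $b\in Y$, one of its lists contains the $h$ highest neighbors of $b$ in $X$ (all of its neighbors in $X$, if there are fewer).*

*Proof.* Form a sample $R$ by taking each point of $X$ independently with probability $1/(2h)$. Let $\bot$ be a symbol below all the points of $X$. For $b\in Y$ define:

- $u(b)$, the highest neighbor of $b$ in $R$, or $\bot$ if there is none;
- $w(b)$, the location of a point nearest to $b$ among the points of $R$ higher than $u(b)$. It is undefined if there are no such points.

Group the points of $Y$ by the pair $(u(b),w(b))$. The list of a group whose first entry is $u$ consists of all $v\in X$ that are higher than $u$ and have a neighbor in the group. Assign this list to every member of the group.

We repeat the construction with $O(\log n)$ independent samples. A sample avoids the $h$ highest neighbors of $b$ with probability at least $1/2$, and then they all belong to the list of $b$. This proves (b).

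*Geometry of a group.* Place the center of the cell of $X$ at the origin, and the center $o$ of the cell of $Y$ on the negative $y$-axis. For $v\in X$ let

$$
g_v(x)=y_v-f(x-x_v),\qquad |x|\le0.02.
$$

For a point $q$ within distance $0.02$ of $o$, the sign of $|vq|-r$ is the sign of $g_v(x_q)-y_q$. The difference $g_v-g_w$ is strictly increasing if $x_v<x_w$, and is constant if $x_v=x_w$. In particular, it is always monotone.

Suppose that $w=w(b)$ is defined. Then $r<|wb|\le1.011$. Let $q_b$ be the point of the segment $wb$ at distance $r$ from $w$, and let $\xi_b$ be its abscissa. Note that $q_b$ is within distance $0.02$ of $o$. We claim that

$$
g_w(\xi_b)\le g_z(\xi_b)\qquad\text{for every } z\in R \text{ higher than } u(b), \tag{2}
$$

$$
g_v(\xi_b)<g_w(\xi_b)\qquad\text{for every neighbor } v\in X \text{ of } b. \tag{3}
$$

For (2), the open disk of radius $r$ around $q_b$ is contained in the open disk of radius $|wb|$ around $b$, and the latter contains no such $z$. For (3), every point $p$ of the segment $bq_b$ satisfies

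$$
\langle v-p,\,w-p\rangle\ \ge\ |wp|\,\bigl(|wp|-|vw|\bigr)\ >\ 0 .
$$

The distance to $v$ therefore strictly decreases as we move from $b$ to $q_b$, so $|vq_b|<r$.

*The size of a list.* Consider all sets obtained by intersecting a suffix of the order on $X$ with an open disk. There are $O(m^4)$ such sets. By a union bound, w.h.p. each of them that is disjoint from $R$ has $O(h\log n)$ elements.

If the second entry of a group is undefined, its list is contained in a suffix that is disjoint from $R$. Otherwise let $(u,w)$ be its label, and let $b_1,b_2$ be members with the smallest and the largest $\xi_b$. By (3) and monotonicity, every $v$ in the list satisfies $g_v<g_w$ at $\xi_{b_1}$ or at $\xi_{b_2}$. The list is thus covered by the two sets

$$
\{v\succ u:\ |vq_{b_i}|<r\},\qquad i=1,2,
$$

which are disjoint from $R$ by (2). So every list has $O(h\log n)$ elements.

*The number of groups.* Call $w$ a *partner* of $u\in R$ if $(u,w)$ labels a group. By (2), distinct partners of $u$ have distinct abscissae.

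Let $w_1,w_2,w_3$ be partners of $u$, from left to right. We show that $w_2$ is not a partner of any $\bar u\prec u$. Let $\xi_1,\xi_3$ be the values $\xi_b$ for members of the groups $(u,w_1)$ and $(u,w_3)$. By (2) and (3),

$$
g_u(\xi_i)<g_{w_i}(\xi_i)\le g_{w_2}(\xi_i),\qquad i=1,3.
$$

Suppose that a group $(\bar u,w_2)$ exists, and let $\xi$ be the value for one of its members. By (2), $g_{w_2}(\xi)$ is at most each of $g_{w_1}(\xi)$, $g_{w_3}(\xi)$ and $g_u(\xi)$. Since $g_{w_1}-g_{w_2}$ and $g_{w_2}-g_{w_3}$ are strictly increasing, the first two inequalities give $\xi_1\le\xi\le\xi_3$. But $g_u-g_{w_2}$ is monotone and is negative at both $\xi_1$ and $\xi_3$. It is therefore negative at $\xi$, contradicting the third inequality.

Consequently, each location is a partner other than the leftmost or the rightmost for at most one $u$. The number of groups with $u\in R$ and $w$ defined is thus at most $3|R|$. There are at most $|R|+2$ other groups. As $|R|=O(m/h+\log n)$ w.h.p., one sample produces lists of total size $O(m\log^2n)$. This proves (a).

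*Implementation.* Build a Voronoi tree over $\bot$ and the points of $R$, in increasing order. For each $b$, descend from the root. If the higher child contains a neighbor of $b$, move to it. Otherwise record the point of that child nearest to $b$, and move to the lower child. The descent ends at $u(b)$, and the nearest recorded point gives $w(b)$.

Next build a Voronoi tree over the groups, sorted by their first entries. For $v\in X$, the groups whose first entry is below $v$ occupy $O(\log n)$ subtrees. Explore these level by level, entering a node only if it contains a neighbor of $v$. This reports all the lists that contain $v$, at a polylogarithmic cost for $v$ and for each reported list. ∎

**Lemma 4.** *There is a value $\kappa=\log^{O(1)}n$ for which the following holds. Given a red block $(X,Y,\preceq)$, we can choose in $\widetilde O(|X|+|Y|)$ time a set $\operatorname{Hub}(b)\subseteq X$ of $\widetilde O(1)$ neighbors for each $b\in Y$. For any fixed matching $N$ in $G_r$ between $X$ and $Y$, w.h.p. each edge $vb\in N$ can be assigned a point $u\in\operatorname{Hub}(b)$ with $u\succeq v$, so that no point is assigned more than $\kappa$ times.*

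*Proof.* We proceed in *phases*. Each phase works on a set $Z\subseteq X$, initially $Z=X$. Put

$$
m=|Z|,\qquad \ell=\lceil\log_2m\rceil,\qquad \theta=2(\ell+1)\lambda,\qquad Z_0=Z.
$$

The phase has *stages* $i=0,\dots,\ell$. Stage $i$ does the following:

1. Apply Lemma 3 to $Z_i$ and $Y$, with $h=h_i=2^{\ell-i}$.
2. Let $Z_{i+1}$ consist of the points of $Z_i$ that occur in at most $\theta$ of the resulting lists.
3. For each $b\in Y$ and each nonempty list assigned to it, draw $\mu=\Theta(\lambda\log n)$ independent uniform elements of the list. Add to $\operatorname{Hub}(b)$ those that lie in $Z_{i+1}$ and are neighbors of $b$.

A stage discards at most $\lambda m/\theta$ points, so the phase discards at most $m/2$ points. The discarded set $Z\setminus Z_{\ell+1}$ is the input to the next phase. There are therefore $O(\log n)$ phases and $O(\log^2n)$ stages, and the bounds on the time and on $|\operatorname{Hub}(b)|$ follow.

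Fix all the lists, and assume that they satisfy Lemma 3. Let $vb\in N$, and consider the phase in which $v\in Z_{\ell+1}$. Let $\rho_i$ be the number of neighbors $u$ of $b$ with $u\in Z_i$ and $u\succeq v$. We have $\rho_0\le h_0$. Let $i\le\ell$ be the largest index with $\rho_i\le h_i$.

By Lemma 3(b), some list $L$ assigned to $b$ at stage $i$ contains all these $\rho_i$ points, including $v$. We *designate* this list for the edge $vb$. Moreover, $\rho_{i+1}\ge h_i/2$. For $i<\ell$ this follows from the choice of $i$, and for $i=\ell$ it holds because $\rho_{\ell+1}\ge1=h_\ell$.

Since $|L|\le\lambda h_i$, each draw of $b$ from $L$ gives one of these $\rho_{i+1}$ points with probability at least $1/(2\lambda)$. W.h.p. some draw does, and we assign that hub to $vb$.

It remains to bound the number of times a point $u$ is assigned. A list $L$ is designated for at most $|L|$ edges, because their red endpoints are distinct elements of $L$. Together, these edges draw any fixed element of $L$ at most $\mu$ times in expectation. A point $u$ can be assigned only in a stage that does not discard it, and in such a stage it occurs in at most $\theta=O(\lambda\log n)$ lists.

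The expected number of relevant draws of $u$, over all stages, is thus $O(\mu\lambda\log^3n)$. The draws are independent, so Chernoff's bound gives the claim with $\kappa=O(\mu\lambda\log^3n)$. ∎

### 3.3 The decision procedure

Start with $M=\emptyset$. In each round, construct the blocks of Lemma 2 and the hubs of Lemma 4, using fresh randomness. Then build the following network $H$.

Every input point is a vertex of capacity $1$, implemented by the usual vertex splitting. A source has arcs to the free red points, and the free blue points have arcs to a sink. There is an arc $a'\to a$ for each matched red point $a$. We add three kinds of gadgets:

- For each near pair $(\sigma,\tau)$, add one vertex, with arcs from the red points of $\sigma$ and arcs to the blue points of $\tau$.
- For each red block $(X,Y,\preceq)$, add vertices $c_u,e_u$ for every $u\in X$. Join the vertices $c_u$ into a directed path, in increasing order. Add the arcs $u\to c_u$ and $c_u\to e_u$, and an arc $e_u\to b$ whenever $u\in\operatorname{Hub}(b)$.
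- For each blue block, add the same gadget with the colors exchanged and the arcs reversed.

The arcs between $c_u$ and $e_u$ have capacity $\kappa$, and all other arcs have capacity $n$. The network has $\widetilde O(n)$ arcs. We compute an integral maximum flow in it.

Next we turn this flow into edges of $G_r$. In each gadget, pair the entering units of flow with the leaving units. For a near pair, any pairing will do, and each resulting pair is an edge of $G_r$.

For a red block, sweep the directed path, keeping the units that have entered but not yet left on a stack. This produces triples $(v,u,b)$ with $v\preceq u$ and $u\in\operatorname{Hub}(b)$, in which each $u$ is the middle entry at most $\kappa$ times. Replace each triple by a walk:

- If $|vb|\le r$, use the edge $vb$.
- Otherwise, if $X$ is free, use the edge $ub$.
- Otherwise use the walk $v\to u'\to u\to b$, which exists by $(\star)$.

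Blue blocks are treated symmetrically. Let $E$ consist of $M$ and all the edges obtained in this way, so that $|E|=O(n)$. We compute a maximum matching in $E$ by another maximum flow computation, and make it the new $M$.

Put $\alpha=1+2\kappa\beta$. We perform $\lceil\alpha\ln n\rceil+1$ rounds and return $M$. If a size bound of Lemma 3 is ever exceeded, we stop at once and return the current matching. The time bound below therefore always holds, and the output is always a matching in $G_r$.

### 3.4 Analysis

Let $\nu$ be the size of a maximum matching in $G_r$. Consider a round that begins with deficiency $F=\nu-|M|$.

**Lemma 5.** *W.h.p., the maximum flow in $H$ has value at least $F$.*

*Proof.* Fix $F$ vertex-disjoint augmenting paths for $M$ in $G_r$, independently of the random choices of this round. Their edges outside $M$ form a matching. Allocate each such edge to a near pair or to a block that contains it.

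An edge allocated to a near pair is routed through the vertex of that pair. For the edges allocated to a red block, apply Lemma 4. If $vb$ is assigned the hub $u$, route it along

$$
v\to c_v\to\cdots\to c_u\to e_u\to b .
$$

Blue blocks are symmetric. These routes respect the capacities $\kappa$, and they visit no additional input points. All $F$ paths can therefore be routed simultaneously. ∎

**Lemma 6.** *If the computed flow has value $F_H$, then $E$ contains a matching with at least $|M|+F_H/\alpha$ edges.*

*Proof.* Start at each free red point that receives flow, and alternately follow the pairings in the gadgets and the arcs of $M$. Since the input points have capacity $1$, we get $F_H$ disjoint sequences of points, each ending at a free blue point.

Substitute the replacement walks. When a triple $(v,u,b)$ in a free red block is replaced by $ub$, the point $v$ is the first point of its sequence, and the walk now starts at the free point $u$ instead. The situation for a free blue block is symmetric. Thus we obtain $F_H$ augmenting walks in $E$.

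A point is visited at most once by the original sequences. It is visited at most $\kappa\beta$ further times as a hub, and at most $\kappa\beta$ further times as the mate of a hub. Lemma 1 now applies. ∎

W.h.p., each round multiplies the deficiency by at most $1-1/\alpha$. After the last round the deficiency is smaller than $1$, and hence is zero. Since $\alpha$ is polylogarithmic, we arrive at the following result. (The case $r=0$ is solved by sorting.)

**Theorem 1.** *Given $n$ red and blue points in the plane and $r\ge0$, a maximum matching in $G_r$ can be computed w.h.p. in $O^*(n)$ time. The algorithm uses $\widetilde O(n)$ time and polylogarithmically many maximum flow computations on networks with $\widetilde O(n)$ arcs.*

## 4 Bottleneck matching and reverse disjoint paths

### 4.1 The optimization procedure

Theorem 1 lets us test whether $r^*\le r$ for any given $r$. We will make only polylogarithmically many tests, so we may assume that all of them are answered correctly.

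**Fixing the scale.** For $\delta\ge0$, join all pairs of points at distance at most $\delta$, regardless of color. Define

$$
K(\delta)=\sum_C\min\bigl(|A\cap C|,\,|B\cap C|\bigr),
$$

where $C$ ranges over the connected components. Let $\delta_0$ be the smallest value with $K(\delta_0)\ge k$. It can be found in $O(n\log n)$ time from a Euclidean minimum spanning tree.

A matching in $G_{r^*}$ stays within the components at distance $r^*$, so $\delta_0\le r^*$. A component at distance $\delta_0$ has diameter at most $n\delta_0$, so $r^*\le n\delta_0$. If $\delta_0=0$ we are done. Otherwise, testing $O(\log n)$ values of the form $1.001^i\delta_0$ and rescaling, we may assume that $1<r^*\le1.001$. The same grid then serves for all the remaining values of $r$.

**How the procedure depends on $r$.** Fix the random choices of the decision procedure. A round consults $r$ only in the following places.

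1. *Sorting by $\eta$ in Case 2 of Lemma 2.* We use a sorting network of depth $O(\log^2n)$. The equality $\eta(u)=\eta(v)$ implies that $u$ and $v$ lie on a circle of radius $r$ centered on the line $x=t$. If $y_u\ne y_v$, there is only one circle through $u$ and $v$ centered on this line, and the comparison can change only at its radius. If $y_u=y_v$, the comparison does not depend on $r$.
2. *Searching the Voronoi trees in Lemma 3.* Each step compares the distance to a nearest neighbor with $r$. The diagrams and the nearest neighbor queries do not involve $r$. All the searches advance together, one level at a time.
3. *Filtering the drawn hubs, and choosing the replacement walks.* These steps compare distances between given pairs of points with $r$.

Each comparison therefore has at most one *critical value*, computable in constant time, on either side of which its outcome is constant. We process all blocks in lockstep. There are $O(\log^2n)$ stages, so the comparisons of a round fall into $O(\log^3n)$ batches. Each batch has size $\widetilde O(n)$ and is determined by the outcomes of the earlier batches. The flow computations receive explicit integer networks and make no comparisons with $r$.

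**The simulation.** Maintain an interval $(r^-,r^+]$ that contains $r^*$, initially $(1,1.001]$, and simulate the decision procedure batch by batch.

For each batch, sort its critical values and perform a binary search among them, using independent, unsimulated runs of the decision procedure. This shrinks the interval until none of these values lies in its interior. Then resolve the whole batch at the midpoint of the interval. At the end, output $r^+$.

To prove correctness, note that the simulated execution is the execution for every $r$ in the final open interval $(r^-,r^+)$. Suppose that $r^*<r^+$. Then this execution is the one for $r=r^*$, and also the one for some $r<r^*$. Its output is a matching in the latter graph, and so has fewer than $k$ edges.

Thus the decision procedure, with the chosen random bits, fails at the fixed value $r^*$. By Theorem 1, w.h.p. this does not happen. A final run at $r^+=r^*$ supplies the matching.

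There are polylogarithmically many batches, and each requires $O(\log n)$ tests. This establishes our main result.

**Theorem 2.** *Given $n$ red and blue points in the plane and an integer $k$, a red–blue matching with $k$ edges whose longest edge is as short as possible can be computed w.h.p. in $O^*(n)$ time.*

### 4.2 Disjoint paths in unit disk graphs

Let $P$ be a set of $n$ points, and let $S,T\subseteq P$ be disjoint. Let $U_r$ be the graph on $P$ that joins pairs at distance at most $r$. Put $I=P\setminus(S\cup T)$. Take red copies of the points of $S\cup I$ and blue copies of the points of $T\cup I$. Let $M_0$ match the two copies of each point of $I$.

The augmenting paths for $M_0$ in $G_r$ correspond to the paths from $S$ to $T$ in $U_r$ whose inner vertices lie in $I$, and this correspondence preserves disjointness. Any path from $S$ to $T$ contains a subpath of this form. Hence $U_r$ has $k$ vertex-disjoint paths from $S$ to $T$ if and only if $G_r$ has a matching with $|I|+k$ edges. The paths can be read off the symmetric difference of that matching and $M_0$. Theorems 1 and 2 therefore give:

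**Theorem 3.** *A maximum collection of vertex-disjoint paths from $S$ to $T$ in $U_r$ can be computed w.h.p. in $O^*(n)$ time. Given $k\le\min(|S|,|T|)$, the smallest $r$ for which there are $k$ such paths can be computed w.h.p. within the same bound.*

**Remark.** All the factors beyond polylogarithmic ones come from the maximum flow algorithm. A flow algorithm that runs in $\widetilde O(m)$ time would give $\widetilde O(n)$ bounds in all three theorems. Lemmas 2 and 3 use both the planar setting and the equality of the radii. We leave open the case of disks of arbitrary radii, higher dimensions, and matchings of minimum total length.
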